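\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\alph*)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sB}{\mathsf B}
\newcommand{\Op}{\mathrm{Op}_\hbar}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
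\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Maximal estimates without H\"ormander's condition and the Nirenberg--Treves conjecture with optimal loss for analytic symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that a pseudodifferential operator $P$ of principal type, whose principal symbol is real analytic and satisfies condition $(\Psi)$, is locally solvable with loss of one derivative. This is the optimal form of the Nirenberg--Treves conjecture. For smooth symbols it is false, by a counterexample of Lerner, and the theorem of Dencker and Lerner loses $3/2$ derivatives. We deduce the result from a maximal estimate in the sense of Helffer and Nourrigat: for analytic symbols, $(\Psi)$ holds if and only if $P^*$ controls $P$ up to terms of lower order. No bracket generating condition is assumed. For smooth symbols we obtain the same estimate with an arbitrarily small loss in the error term.
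\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}
After elliptic operators, the simplest operators are those of principal type. Let $P$ be a properly supported pseudodifferential operator of order $m$ on an open set $\Omega\subseteq\R^d$, with homogeneous principal symbol $p$ and lower order terms in $S^{m-1}_{1,0}$. It is of \emph{principal type} if $d_\xi p\neq0$ wherever $p=0$. It is \emph{locally solvable at $x_0$ with loss of $\delta$ derivatives} if for each $s\in\R$ there is a neighbourhood $V$ of $x_0$ such that, for all $f\in H^s_{loc}$, the equation $Pu=f$ in $V$ has a solution $u\in H^{s+m-\delta}_{loc}$. Elliptic operators lose nothing, and $\partial_{x_1}$ loses exactly one derivative.

Nirenberg and Treves \cite{NT} found the geometric condition which governs solvability. The symbol $p$ satisfies \emph{condition $(\Psi)$} if, for every smooth homogeneous function $c$, the function $\Im(cp)$ never passes from negative to positive values along an oriented null bicharacteristic of $\Re(cp)$ on which $c\neq0$.

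\begin{thm}[\cite{NT,BF}]\label{thm:BF}
A differential operator of principal type which satisfies $(\Psi)$ is locally solvable with loss of one derivative.
\end{thm}

Nirenberg and Treves conjectured that $(\Psi)$ also characterizes solvability of pseudodifferential operators, and the expected loss was again one derivative. Necessity was proved by Moyer and H\"ormander \cite[Section 26.4]{Hor}. Sufficiency with the expected loss holds in dimension two \cite{Ler88}, and for symbols of finite type \cite{Ego}, \cite[Chapter 27]{Hor}. In general one has the following.

\begin{thm}[\cite{Ler94,Den,Ler06}]\label{thm:DL}
A pseudodifferential operator of principal type which satisfies $(\Psi)$ is locally solvable with loss of $3/2$ derivatives. In dimension three there is such an operator which is not locally solvable with loss of one derivative.
\end{thm}

Lerner's counterexample is not analytic. For analytic operators, Tr\'epreau \cite{Tre} proved solvability in microfunctions, which gives no Sobolev estimate. To our knowledge, no loss smaller than $3/2$ was known for general analytic symbols. In this article we show that for such symbols the original expectation is correct.

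\begin{thmx}\label{thmA}
Let $P$ be a pseudodifferential operator of principal type whose principal symbol is real analytic and satisfies $(\Psi)$. Then $P$ is locally solvable at every point with loss of one derivative.
\end{thmx}

The dimension is arbitrary and the lower order terms need not be analytic.

\paragraph{Maximal estimates.}
Write $P^*=U_1+iU_2$ with $U_1,U_2$ symmetric. Following Helffer and Nourrigat \cite{HN}, a \emph{maximal estimate} for a polynomial in $U_1,U_2$ says that the polynomial controls every monomial of the same degree. They conjectured that such estimates are detected by injectivity in a cone of representations of a nilpotent Lie group. For polynomials in vector fields this was proved by Androulidakis, Mohsen and Yuncken \cite{AMY}, and microlocally by Mohsen \cite{Moh}. First order pseudodifferential systems were treated by Nourrigat \cite{Nou91}.

These works assume H\"ormander's bracket generating condition. For $U_1+iU_2$ this is the finite type condition, and the difficulty of the solvability problem lies where it fails. Our main theorem gives the maximal estimate without it.

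\begin{thmx}\label{thmB}
Let $P$ be of order $m$ and of principal type, with real analytic principal symbol $p$, and let $x_0\in\Omega$. The four statements below are equivalent.
\begin{enumerate}
\item The symbol $p$ satisfies $(\Psi)$ over a neighbourhood of $x_0$.
\item There is a neighbourhood $V$ of $x_0$ such that for every $s\in\R$,
\[
\norm{Pu}_s\leq C_s\big(\norm{P^*u}_s+\norm u_{s+m-1}\big),\qquad u\in C^\infty_c(V).
\]
\item The operator $P$ is locally solvable at $x_0$ with loss of one derivative.
\item For every smooth $f$ there is a distribution $u$ with $Pu=f$ near $x_0$.
\end{enumerate}
\end{thmx}

\begin{ex}
On $\R^3$ with coordinates $(t,x_1,x_2)$, let $a\geq0$ and $b$ be real analytic functions with $\partial_tb\geq0$. The symbol
\[
p=\tau-ia\,\big(\xi_1+b\sqrt{\tau^2+|\xi|^2}\big)
\]
satisfies $(\Psi)$, so Theorem \ref{thmA} applies. Take for instance $a=t^2+x_1^2$ and $b=tx_1^2x_2^2$. Then $\Im p$ does change sign along bicharacteristics of $\tau$, which cannot happen in Theorem \ref{thm:BF}. The symbol is not of finite type either, since all Poisson brackets of $\Re p$ and $\Im p$ vanish on $\{\tau=\xi_1=x_2=0\}$.
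\end{ex}

For smooth symbols the same proof gives the following.

\begin{thmx}\label{thmC}
Let $P$ be of order $m$ and of principal type, with smooth principal symbol satisfying $(\Psi)$. For every $V\Subset\Omega$, $s\in\R$ and $\epsilon>0$,
\[
\norm{Pu}_s\leq C\big(\norm{P^*u}_s+\norm u_{s+m-1+\epsilon}\big),\qquad u\in C^\infty_c(V).
\]
\end{thmx}

One cannot take $\epsilon=0$, because of Theorem \ref{thm:DL} and because our proof of (b)$\implies$(c) does not use analyticity. We do not improve the loss $3/2$ for general smooth symbols.

\paragraph{Method.}
Microlocally $P^*$ is a multiple of $L=\partial_t-Q(t)$, with $Q(t)$ self-adjoint. For analytic symbols, the iterated commutators of $\partial_t$ and $Q$ form a finitely generated module. This takes the place of H\"ormander's condition: when we zoom in on a short time interval, the commutators converge to a representation of a fixed nilpotent group. Condition $(\Psi)$ forces the limit of $Q(t)$ to be a nonnegative scalar polynomial times an increasing family of operators. Representations of this kind form a closed cone on which $L$ is injective. This gives an estimate at each time scale, and we sum over scales with a partition of unity built from resolvents.

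Several ideas come from earlier work. The use of a closed cone of representations is due to Helffer and Nourrigat \cite{HN,Nou91}. Our one deep input is the theorem of Nourrigat and Hebisch on such cones \cite{Nou87,Heb}, and Hebisch's construction is also a key ingredient of \cite{AMY}. We borrow from \cite{AMY} the device of multiplying a whole filtration by one cutoff. Polynomial models, and cutoffs with a large parameter, appear in the proof of Egorov's theorem \cite[Chapter 27]{Hor}. Factorization through an increasing function is central in \cite{Den,Ler06}. Our partition of phase space is a variant of that of \cite{BF}.

\paragraph{Structure of the paper.}
\begin{itemize}
\item Section \ref{sec:cone} introduces the cone of monotone representations and proves injectivity on it.
\item Section \ref{sec:model} states the maximal estimate for $\partial_t-Q(t)$ and reduces it to an estimate at one scale.
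\item Section \ref{sec:scale} proves the estimate at one scale.
\item Section \ref{sec:proofs} deduces Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}.
\end{itemize}

\paragraph{Conventions.}
\begin{enumerate}
\item We write $a^w$ for the Weyl quantization and $\Op(a)=a^w(x,\hbar D)$. The Poisson bracket is normalized by $\{\xi,x\}=1$. Norms without a subscript are Hilbert space norms or operator norms.
\item We use two standard facts, see \cite[Chapter 2]{Ler10}. Suppose that all derivatives of order at least $2$ of $a$ and $b$ are $O(\alpha)$ and $O(\beta)$ respectively. The integral remainder in the composition formula and the Calder\'on--Vaillancourt theorem give, in operator norm,
\begin{equation}\label{eq:product}
a^wb^w=\big(ab+\tfrac1{2i}\{a,b\}\big)^w+O(\alpha\beta).
\end{equation}
This also holds for symbols with values in operators between Hilbert spaces. If $a\geq0$, comparison with the anti-Wick quantization gives
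\begin{equation}\label{eq:garding}
a^w\geq-C\alpha.
\end{equation}
\item For a unitary representation, $d\pi(Z)=\frac{d}{ds}\big|_{s=0}\pi(\exp sZ)$. In the orbit method, a linear form $l$ corresponds to the representation induced from $e^{il}$.
\end{enumerate}

\section{Monotone representations}\label{sec:cone}
This section concerns nilpotent groups only.
\begin{itemize}
\item Section \ref{sec:prelim} collects the results that we quote.
\item Section \ref{sec:thecone} defines the cone and proves a uniform estimate on it.
\end{itemize}

\subsection{Preliminaries}\label{sec:prelim}
Fix $N\geq2$. Let $\fg$ be the free nilpotent Lie algebra of step $N$ on two generators $X_1,X_2$, graded by the length of brackets. Let $\fh$ be the ideal generated by $X_2$, so that $\fg=\R X_1\oplus\fh$. Let $G$ and $H$ be the simply connected groups. We fix a homogeneous basis $Z_1,\dots,Z_J$ of $\fh$, of degrees $d_1,\dots,d_J$, with $Z_1=X_2$ and $Z_2=[X_1,X_2]$. For $Z\in\fh$ put $Z(t)=e^{t\ad X_1}Z$.

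The \emph{support} of a unitary representation is the union of the coadjoint orbits of the irreducible representations that it weakly contains. We use the following facts from the orbit method \cite{Kir,Bro,CG}. Here $\sigma$ is a unitary representation of $H$ on a Hilbert space $\cK$.
\begin{enumerate}[label=(O\arabic*)]
\item For $Z\in\fh$, one has $-i\,d\sigma(Z)\geq0$ if and only if $l(Z)\geq0$ for all $l\in\supp\sigma$.
\item The induced representation $\Ind\sigma$ of $G$ acts on $L^2(\R;\cK)$ by $X_1\mapsto\partial_t$ and $Z\mapsto d\sigma(Z(t))$. Its smooth vectors are smooth maps $\R\to C^\infty(\sigma)$. Its support lies in any closed $\Ad^*(G)$-invariant set containing $\{l:l|_\fh\in\supp\sigma\}$.
\item Let $\pi$ and $\sigma$ be the irreducible representations attached to $l\in\fg^*$ and $l|_\fh$. Then $\pi\simeq\Ind\sigma$ or $\pi|_H\simeq\sigma$.
\end{enumerate}

\begin{thm}[\cite{Nou87,Heb}]\label{thm:cone}
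Let $\Gamma\subseteq\fg^*$ be closed and invariant under the coadjoint action and the graded dilations. Let $D=X_1+iX_2$. Suppose that $d\pi(D)$ is injective on $C^\infty(\pi)$ for every nontrivial irreducible $\pi$ with orbit in $\Gamma$. Then there is $C$ such that, for all these $\pi$,
\begin{equation}\label{eq:cone}
\norm{d\pi(X_1)v}+\norm{d\pi(X_2)v}\leq C\norm{d\pi(D)v},\qquad v\in C^\infty(\pi).
\end{equation}
\end{thm}

Let us recall why this holds. Hebisch constructs a homogeneous kernel $W$, which we may take of order one, that vanishes on $\Gamma$ and is injective off $\Gamma$. Then $D^*D+W^*W$ satisfies the Rockland condition, so it has a homogeneous left inverse $S$ by \cite{CGGP}. On $\Gamma$ we get $d\pi(X_k)=\pi(X_kSD^*)\,d\pi(D)$, and $X_kSD^*$ has order zero.

By direct integral decomposition, \eqref{eq:cone} holds in every unitary representation supported in $\Gamma$. By density it holds for all $C^1$ vectors, that is, vectors in the domain of every generator.

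\subsection{The cone}\label{sec:thecone}
\begin{definition}\label{def:monotone}
Let $\sigma$ be a unitary representation of $H$, and put $\sQ(t)=-i\,d\sigma(X_2(t))$. We call $\sigma$ \emph{monotone} if there is a nonzero polynomial $e\geq0$ of degree less than $N$ such that
\[
e(s)\sQ(t)-e(t)\sQ(s)\geq0\qquad\text{for all }s<t.
\]
We denote by $\Gamma$ the set of $l\in\fg^*$ for which the irreducible representation attached to $l|_\fh$ is monotone.
\end{definition}

\begin{prop}\label{prop:rockland}
The set $\Gamma$ satisfies the hypotheses of Theorem \ref{thm:cone}.
\end{prop}
\begin{proof}
By (O1), $l\in\Gamma$ if and only if there is $e$ as above with
\[
l\big(\Ad(h)(e(s)X_2(t)-e(t)X_2(s))\big)\geq0,\qquad h\in H,\ s<t.
\]
We may normalize $e$ to lie in a compact set, so $\Gamma$ is closed. It is invariant under $H$. The element $\exp(sX_1)$ translates $e$, and a dilation rescales its argument. Hence $\Gamma$ is invariant under $G$ and under dilations.

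Let $l\in\Gamma\setminus\{0\}$, let $\pi,\sigma$ be as in (O3), and let $v\in C^\infty(\pi)$ satisfy $d\pi(D)v=0$. If $\pi=\Ind\sigma$, then $v$ is a function $v(t)$. If $\pi|_H=\sigma$, put $v(t)=\pi(\exp tX_1)v$. In both cases $v(t)$ is a smooth curve in $C^\infty(\sigma)$ with $v'=\sQ(t)v$, and $\norm{v(t)}^2$ is integrable or constant.

For $x\in C^\infty(\sigma)$, the rational function $\ip{\sQ(t)x,x}/e(t)$ is nondecreasing on $\{e\neq0\}$, so it has no real pole. Thus $\sQ$ vanishes at each real zero of $e$ to at least the same order as $e$. So $\sB=\sQ/e$ is a smooth function with values in the finite dimensional space $-i\,d\sigma(\fh)$, and $\sB'\geq0$. Put $E(t)=\ip{\sB(t)v(t),v(t)}$. Then
\[
E'=2e\norm{\sB v}^2+\ip{\sB'v,v}\geq0,\qquad \big(\norm v^2\big)'=2eE.
\]
If $E(t_1)>0$ for some $t_1$, then $\norm{v(t)}\to\infty$ as $t\to+\infty$. If $E(t_1)<0$, the same happens as $t\to-\infty$. Hence $E=0$, so $\sQ(t)v(t)=0$ and $v(t)$ is constant. In the first case this gives $v=0$. In the second, $v$ is killed by $d\pi(X_1)$ and $d\pi(X_2)$, and $v=0$ because $\pi$ is irreducible and nontrivial.
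\end{proof}

\begin{cor}\label{cor:approx}
There is $C_1$, depending only on $N$, with the following property. Let $\sigma$ be monotone, $\pi=\Ind\sigma$, $v$ a $C^1$ vector of $\pi$, and $K\geq1$. Then there is $w\in C^\infty(\pi)$ with
\[
\norm{v-w}+K^{-1}\sum_a\norm{d\pi(Z_a)w}\leq C_1K^{-1/N}\norm{d\pi(D)v}.
\]
\end{cor}
\begin{proof}
By (O1) and (O2), $\pi$ is supported in $\Gamma$, so \eqref{eq:cone} holds. Integrating along horizontal curves gives $\norm{\pi(x)v-v}\leq C|x|\,\norm{d\pi(D)v}$, where $|x|$ is the Carnot--Carath\'eodory norm of $x\in G$.

Take $\varphi\in C^\infty_c(G)$ of integral one, let $\varphi_\epsilon$ be its $L^1$-normalized dilate, and put $w=\pi(\varphi_\epsilon)v$. Then $\norm{v-w}\leq C\epsilon\norm{d\pi(D)v}$. Invariant derivatives of $\varphi$ have integral zero, so $\norm{d\pi(Z_a)w}\leq C\epsilon^{1-d_a}\norm{d\pi(D)v}$. Choose $\epsilon=K^{-1/N}$.
\end{proof}

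\section{The model operator}\label{sec:model}
We now turn to the semiclassical form of the maximal estimate.
\begin{itemize}
\item Section \ref{sec:statement} states it and records the commutation relations.
\item Section \ref{sec:kappa} introduces a measure of regularity at a given time scale.
\item Section \ref{sec:sum} carries out the summation over scales.
\end{itemize}

\subsection{Statement and commutation relations}\label{sec:statement}
Let $q(t,z)$ be a real smooth function near the origin of $\R\times\R^{2n}$ such that
\begin{equation}\label{eq:psi}
q(s,z)>0\ \text{ and }\ s<t\quad\implies\quad q(t,z)\geq0.
\end{equation}
We write $\nabla$ for the gradient in $z$. Map the free Lie algebra on $X_1,X_2$ to the Poisson algebra by $X_1\mapsto\tau$ and $X_2\mapsto q$. If $Z$ lies in the ideal generated by $X_2$, its image $q_Z$ does not depend on $\tau$. From now on $Z,W$ denote homogeneous elements of this ideal and $|Z|$ is the degree. Those of degree at most $N$ are identified with elements of $\fh$.

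The next lemma is the only use of analyticity in Sections \ref{sec:model} and \ref{sec:scale}.

\begin{lemma}\label{lem:noether}
Suppose that $q$ is real analytic. There are $N\geq2$ and a neighbourhood of the origin on which the following hold, with real analytic coefficients.
\begin{enumerate}
\item Every $q_Z$ is a linear combination of $q_{Z_1},\dots,q_{Z_J}$.
\item The vector $\partial_t^N\nabla q$ is a linear combination of the $\partial_t^k\nabla q$ with $k<N$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ring of convergent power series is Noetherian. So for large $N$ both statements hold for germs at the origin. Choose a neighbourhood on which (b) holds and (a) holds for $|Z|=N+1$. There, the module generated by the $q_{Z_a}$ is stable under $\partial_t$ and $\{q,\cdot\}$, so it contains every $q_Z$.
\end{proof}

We treat two cases together. Let $0<\hbar\leq1$.
\begin{itemize}
\item In the \emph{analytic case}, $N$ is given by Lemma \ref{lem:noether} and $\mu_*=1$.
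\item In the \emph{smooth case}, $N\geq2$ is arbitrary and $\mu_*=\hbar^{-1/N}$.
\end{itemize}
Fix $T>0$ and a ball $B$ centred at $0$ such that $[-2T,2T]\times\overline B$ lies in the neighbourhood under consideration. Fix nonnegative $\chi,\psi\in C^\infty_c(B)$ such that $\psi$ is the square of a real smooth function, $\psi=1$ near $0$, and $\chi=1$ near $\supp\psi$. Put
\[
F_Z(t)=\hbar^{-1}\Op(\chi q_Z(t)),\qquad F_a=F_{Z_a},\qquad Q=F_1,\qquad L=\partial_t-Q,\qquad\Pi=\Op(\psi).
\]
The $F_Z(t)$ are bounded self-adjoint operators on $L^2(\R^n)$, of norm $O(\hbar^{-1})$.

\begin{thm}\label{thm:model}
There is $C$ such that for all $0<\hbar\leq1$ and $u\in C^\infty_c((-T,T);L^2(\R^n))$,
\[
\norm{\partial_tu}+\norm{Qu}\leq C\big(\norm{Lu}+\mu_*\norm u+\hbar^{-1/2}\norm{(1-\Pi)u}\big).
\]
\end{thm}

Integration by parts gives
\begin{equation}\label{eq:identity}
\norm{Lu}^2=\norm{\partial_tu}^2+\norm{Qu}^2+\ip{F_2u,u},
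\end{equation}
so the task is to bound the last term.

The letter $\cB$ will stand for any operator $\Op(c)$, where each $z$-derivative of $c$ is bounded uniformly in all parameters. Note that $[F_Z,\cB]=\cB$. Since
\[
\{\chi q_Z,\chi q_W\}=\chi\cdot\chi q_{[Z,W]}+\{\chi,q_W\}\,\chi q_Z+\{q_Z,\chi\}\,\chi q_W,
\]
the symbolic calculus gives
\begin{equation}\label{eq:rel}
\partial_tF_Z=F_{[X_1,Z]},\qquad i[F_Z,F_W]=\Op(\chi)F_{[Z,W]}+\cB F_Z+\cB F_W+\cB.
\end{equation}
Moreover
\begin{equation}\label{eq:long}
F_Z=\sum_a\cB F_a+\mu_*^N\cB\qquad\text{if }|Z|>N.
\end{equation}
This follows from Lemma \ref{lem:noether}(a) in the analytic case, and from $\mu_*^N=\hbar^{-1}$ in the smooth case.

\subsection{Regularity at one scale}\label{sec:kappa}
Let $K\geq1$ be a parameter. Constants called $C$ do not depend on $K$ until $K$ is fixed at the end of Section \ref{sec:sum}. For $\mu>0$ and $1\leq a\leq J$ put
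\[
Y_0=\frac{\mu_*}{K\mu^2},\qquad Y_a=\frac{F_a}{K\mu^{\max(d_a,2)}},\qquad A_\mu=\sum_{a=0}^JY_a^2,\qquad\Theta_\mu=(1+A_\mu)^{-1}.
\]
These operators act for each $t$ separately. Define a seminorm by
\begin{equation}\label{eq:kappa}
\kappa_\mu(v)^2=\ip{A_\mu\Theta_\mu v,v}=\min_w\big(\norm{v-w}^2+\ip{A_\mu w,w}\big).
\end{equation}
The minimum is attained at $w=\Theta_\mu v$. This is a $K$-functional in the sense of interpolation theory. It measures the part of $v$ on which some commutator is large compared to the time scale $\mu^{-1}$. Finally put
\[
\cN_\mu(v)^2=\mu^{-2}\norm{Lv}^2+\norm v^2+\ip{A_\mu v,v}.
\]

\begin{thm}\label{thm:scale}
There is $C$ with the following property. For each $K\geq1$ there is $\mu_0$ such that for $0<\hbar\leq1$, $\mu\geq\max(\mu_0,\mu_*)$ and $v\in C^\infty_c((-T,T);L^2(\R^n))$,
\[
\kappa_\mu(\Pi v)\leq CK^{-1/N}\cN_\mu(v).
\]
\end{thm}

We prove this in Section \ref{sec:scale}. First we show that it implies Theorem \ref{thm:model}.

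\subsection{Proof of Theorem \ref{thm:model}}\label{sec:sum}
We cut $u$ into pieces with the operators $S_\mu=A_\mu\Theta_\mu^2=\Theta_\mu-\Theta_\mu^2$.

\begin{lemma}\label{lem:pieces}
\begin{enumerate}
\item $\int_0^\infty\norm{S_\mu f}^2\,\frac{d\mu}\mu\leq\frac14\norm f^2$.
\item If $\mu\geq\mu_*$, then $\cN_\mu(S_\mu u)\leq\mu^{-1}\norm{S_\mu Lu}+C\kappa_\mu(u)$ and $\norm{[\Pi,S_\mu]}\leq C\mu^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $-\mu\partial_\mu A_\mu\geq4A_\mu$, so $\mu\partial_\mu\Theta_\mu\geq4\Theta_\mu A_\mu\Theta_\mu\geq4S_\mu^2$. Integrate, using $0\leq\Theta_\mu\leq1$.

(b) Let $X$ be $\partial_t$ or $iQ$. By \eqref{eq:rel}, \eqref{eq:long} and $\mu\geq\mu_*$, we have $[X,Y_a]=\mu\sum_{b=0}^J\cB Y_b$. Here the terms $\cB$ and $\mu_*^N\cB$ are accounted for by $b=0$. The operator $[X,Y_a]$ is self-adjoint, so
\[
|\ip{[X,A_\mu]v,w}|\leq C\mu\,\norm{A_\mu^{1/2}v}\,\norm{A_\mu^{1/2}w}.
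\]
As $[X,\Theta_\mu]=-\Theta_\mu[X,A_\mu]\Theta_\mu$, we obtain
\[
\norm{[X,\Theta_\mu]u}\leq C\mu\norm{A_\mu^{1/2}\Theta_\mu u}\leq C\mu\,\kappa_\mu(u).
\]
Since $\kappa_\mu(\Theta_\mu u)\leq\kappa_\mu(u)$, it follows that $\norm{[L,S_\mu]u}\leq C\mu\,\kappa_\mu(u)$. By the spectral theorem, $\norm{S_\mu u}$ and $\norm{A_\mu^{1/2}S_\mu u}$ are at most $\kappa_\mu(u)$. This proves the first bound. The second follows in the same way from $\norm{[\Pi,Y_a]}\leq C\mu^{-2}$ and $\norm{Y_a\Theta_\mu}\leq1$.
\end{proof}

Put
\[
\Sigma^2=\int_0^\infty\mu^2\kappa_\mu(u)^2\,\frac{d\mu}\mu,\qquad\Sigma_1^2=\int_0^\infty\mu^2\kappa_\mu(S_\mu u)^2\,\frac{d\mu}\mu.
\]
Both are finite, because $\kappa_\mu\leq\norm\cdot$ and $\norm{A_\mu}\leq C\hbar^{-2}\mu^{-4}$ for $\mu\geq1$. The next lemma is a form of Marchaud's inequality.

\begin{lemma}\label{lem:marchaud}
$\Sigma\leq C\Sigma_1$.
\end{lemma}
\begin{proof}
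Let $R=32^{2N}$. Then $A_{4\mu}\leq4^{-4}A_\mu$ and $A_{32\mu}\geq A_\mu/R$. Write $u=u_1+u_2+u_3$ using the spectral projections of $A_\mu$ for $[0,1]$, $(1,R]$ and $(R,\infty)$. By the spectral theorem, and because \eqref{eq:kappa} increases with $A_\mu$,
\[
\norm{A_\mu^{1/2}u_1}\leq\sqrt2\,\kappa_\mu(u),\qquad\norm{u_2}\leq C\kappa_\mu(S_\mu u),\qquad\norm{u_3}\leq\sqrt2\,\kappa_{32\mu}(u).
\]
Taking $w=u_1$ in \eqref{eq:kappa} gives
\[
\kappa_{4\mu}(u)\leq C\kappa_\mu(S_\mu u)+\sqrt2\,\kappa_{32\mu}(u)+\tfrac{\sqrt2}{16}\kappa_\mu(u).
\]
Multiply by $\mu$ and take the norm in $L^2(d\mu/\mu)$. We get $\frac14\Sigma\leq C\Sigma_1+\frac{3\sqrt2}{32}\Sigma$, and $\frac{3\sqrt2}{32}<\frac14$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Let $\mu_1=\max(\mu_0,\mu_*)$. For $\mu\geq\mu_1$, Theorem \ref{thm:scale} applied to $S_\mu u$ and Lemma \ref{lem:pieces}(b) give
\[
\mu\,\kappa_\mu(S_\mu u)\leq CK^{-1/N}\big(\norm{S_\mu Lu}+\mu\,\kappa_\mu(u)\big)+C\mu^{-1}\norm u+\mu\norm{S_\mu}\,\norm{(1-\Pi)u}.
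\]
Here $\norm{S_\mu}\leq\min(1,C\hbar^{-2}\mu^{-4})$. For $\mu\leq\mu_1$ we use $\kappa_\mu(S_\mu u)\leq\norm u$. Lemmas \ref{lem:pieces}(a) and \ref{lem:marchaud} then yield
\[
\Sigma\leq CK^{-1/N}\big(\norm{Lu}+\Sigma\big)+C\mu_1\norm u+C\hbar^{-1/2}\norm{(1-\Pi)u}.
\]
Fix $K$ with $CK^{-1/N}\leq\frac12$. Then $\Sigma$ is bounded by the right-hand side in Theorem \ref{thm:model}.

Finally $A_\mu\geq Y_2^2$, and $\int_0^\infty\frac{y^2}{\mu^4+y^2}\,\mu\,d\mu=\frac\pi4|y|$. So \eqref{eq:kappa} gives $\ip{|F_2|u,u}\leq\frac4\pi K\Sigma^2$. We conclude by \eqref{eq:identity}.
\end{proof}

\begin{remark}
The last step also bounds $\ip{|F_a|^{2/d_a}u,u}$ when $d_a\geq2$. If $q_{Z_a}(0)\neq0$, the smooth case with $N>d_a$ therefore gives Egorov's subelliptic estimate, with the sharp gain $1/d_a$.
\end{remark}

\section{Proof of Theorem \ref{thm:scale}}\label{sec:scale}
The proof is by compactness.
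\begin{itemize}
\item Section \ref{sec:loc} localizes in time and in phase space.
\item Section \ref{sec:limit} builds a representation of $H$ from a sequence $\mu_j\to\infty$.
\item Section \ref{sec:mono} shows that its localized part is monotone. This is where \eqref{eq:psi} is used.
\item Section \ref{sec:end} applies Corollary \ref{cor:approx}.
\end{itemize}

\subsection{Localization}\label{sec:loc}
If $\mu\geq\hbar^{-1/2}$, then $\norm{A_\mu}\leq CK^{-2}$ and there is nothing to prove. So we assume that $\mu$ is large and $\mu_*\leq\mu\leq\hbar^{-1/2}$.

The operators $A_\mu$ and $\Pi$ commute with functions of $t$. A partition of unity $\sum_k\theta(\mu t-k)^2=1$ therefore reduces us to $v$ supported in $|t-t_0|<1/\mu$, with $|t_0|\leq3T/2$. We replace $t$ by $t_0+t/\mu$, and conjugate by the unitary dilation that turns $\Op(f)$ into $f(\hbar^{1/2}\cdot)^w$. Put
\[
g_Z(t,z)=\mu^{-|Z|}\hbar^{-1}(\chi q_Z)(t_0+t/\mu,\hbar^{1/2}z),\qquad G_Z(t)=g_Z(t)^w.
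\]
We abbreviate $g_a=g_{Z_a}$, $G_a=G_{Z_a}$ and $g=g_1$. Then $\mu^{-1}L$ becomes $\partial_t-G_1(t)$, the function $g$ satisfies \eqref{eq:psi} for all $z$, and
\begin{equation}\label{eq:hess}
|\partial_z^\alpha g_Z|\leq C_{\alpha,Z}\,\mu^{-1}\hbar^{|\alpha|/2-1}.
\end{equation}
In particular the derivatives of order at least $2$ are $O(\mu^{-1})$. Define
\[
\gamma(z)=\sum_{k<N}|\partial_t^k\nabla g(0,z)|,\qquad\ell=\gamma+\mu^{-1/3},\qquad r=\mu^{1/2}\ell.
\]
Let $U$ be the interior of $\{z:\chi(\hbar^{1/2}z)=1\}$.

\begin{lemma}\label{lem:gradient}
For $z\in U$ and $t$ in a bounded set,
\begin{equation}\label{eq:ode}
|\partial_t^N\nabla g|\leq C\mu^{-1}\Big(1+\sum_{k<N}|\partial_t^k\nabla g|\Big),\qquad|\nabla g_a(t,z)|\leq C\ell(z).
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from Lemma \ref{lem:noether}(b) in the analytic case, and from $\mu^N\geq\hbar^{-1}$ in the smooth case. By Gronwall's lemma it gives $|\partial_t^k\nabla g(t,z)|\leq C\ell(z)$ for $k<N$.

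The function $q_{Z_a}$ is a linear combination of iterated Poisson brackets of the $\partial_t^kq$ with $k<d_a$. The gradient of a bracket of $j$ functions is a sum of products of $j$ factors. Each factor is differentiated in $z$, and there are $2j-1$ derivatives in total. So some factor is differentiated exactly once. Hence $|\nabla q_{Z_a}|\leq C\sum_{k<d_a}|\partial_t^k\nabla q|$. Rescaling gives the second bound.
\end{proof}

By \eqref{eq:hess}, the function $r$ has Lipschitz constant $O(\mu^{-1/2})$, and $\mu^{1/6}\leq r\leq C\mu^{-1/2}\hbar^{-1/2}$. So $|dz|^2/r^2$ is a slowly varying metric. By \cite[Section 1.4]{Hor} there are points $z_\nu$ and real functions $\eta_\nu,\phi_\nu$ with the following properties, where $r_\nu=r(z_\nu)$.
\begin{itemize}
\item $\sum_\nu\eta_\nu^2=\psi(\hbar^{1/2}\cdot)$, and $\phi_\nu=1$ near $\supp\eta_\nu$.
\item $\phi_\nu$ is supported in $B(z_\nu,r_\nu)$. These balls lie in $U$ and have bounded overlap.
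\item The derivatives of order $k$ of $\eta_\nu$ and $\phi_\nu$ are $O(r_\nu^{-k})$.
\end{itemize}
Regard $(\eta_\nu)$ as a symbol with values in $\ell^2$, and $(\phi_\nu)$ as a symbol with values in diagonal operators. Then \eqref{eq:product}, \eqref{eq:hess} and \eqref{eq:ode} give, for bounded $t$,
\begin{equation}\label{eq:ims}
\begin{aligned}
&\sum_\nu(\eta_\nu^w)^2=\Pi+O(\mu^{-2/3}),&&\big((1-\phi_\nu^w)\eta_\nu^w\big)_\nu=O(\mu^{-2/3}),\\
&\big([G_a(t),\eta_\nu^w]\big)_\nu=O(\mu^{-1/2}),&&[G_a(t),\phi_\nu^w]=O(\mu^{-1/2}).
\end{aligned}
\end{equation}
Families indexed by $\nu$ are viewed as operators from $L^2$ to $\ell^2(L^2)$.

\begin{prop}\label{prop:local}
Let $C_1$ be as in Corollary \ref{cor:approx}. For each $K$ there is $\mu_0$ such that for $\mu\geq\mu_0$, all $\hbar,t_0,\nu$ as above, and all $v\in C^\infty_c((-1,1);L^2(\R^n))$,
\[
\kappa_\mu(v)\leq2C_1K^{-1/N}\big(\cN_\mu(v)+\mu^{1/2}\norm{(1-\phi_\nu^w)v}\big).
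\]
\end{prop}

This implies Theorem \ref{thm:scale}. Indeed, test \eqref{eq:kappa} for $\Pi v$ with $w=\sum_\nu\eta_\nu^w\Theta_\mu\eta_\nu^wv$. By \eqref{eq:ims} and Proposition \ref{prop:local},
\[
\kappa_\mu(\Pi v)^2\leq C\sum_\nu\kappa_\mu(\eta_\nu^wv)^2+C\mu^{-1}\norm v^2\leq C\big(K^{-2/N}+\mu^{-1}\big)\cN_\mu(v)^2.
\]

To prove Proposition \ref{prop:local}, fix $K$. Consider sequences $\mu_j\to\infty$, $\hbar_j$, $t_{0,j}$, $\nu_j$ and $v_j$ with
\begin{equation}\label{eq:normal}
\cN_{\mu_j}(v_j)+\mu_j^{1/2}\norm{(1-\phi_{\nu_j}^w)v_j}\leq1.
\end{equation}
All limits are now taken along a fixed free ultrafilter. It is enough to show that
\begin{equation}\label{eq:goal}
\lim\kappa_{\mu_j}(v_j)\leq C_1K^{-1/N}.
\end{equation}
We mostly drop the index $j$. We write $\phi=\phi_{\nu_j}$ and $z_*=z_{\nu_j}$, and $\gamma,\ell,r$ denote the values at $z_*$.

\subsection{The limit representation}\label{sec:limit}
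After rescaling, \eqref{eq:rel} and \eqref{eq:long} become
\begin{equation}\label{eq:relG}
\begin{aligned}
&\partial_tG_Z=G_{[X_1,Z]},\qquad[G_Z,\cB]=\mu^{-1}\cB,\\
&i[G_Z,G_W]=\chi^wG_{[Z,W]}+\mu^{-1}(\cB G_Z+\cB G_W+\cB),\\
&G_Z=\mu^{-1}\Big(\sum_a\cB G_a+\cB\Big)\quad\text{if }|Z|>N,
\end{aligned}
\end{equation}
where $\chi^w$ stands for the rescaled $\Op(\chi)$. When $t$ is omitted from $G_Z$ in this subsection, it is $0$. Put $\Delta=1+\sum_aG_a^2$. By \eqref{eq:relG} and Gronwall's lemma, for bounded $t$,
\begin{equation}\label{eq:gronwall}
C^{-1}\ip{\Delta w,w}\leq\norm w^2+\sum_a\norm{G_a(t)w}^2\leq C\ip{\Delta w,w}.
\end{equation}

Let $n_k(w)$ be the maximum of $\norm{Mw}$ over all products $M$ of at most $k$ of the $G_a$.

\begin{lemma}\label{lem:nelson}
For each $k$, $n_k(w)\leq C_k\norm{\Delta^kw}$.
\end{lemma}
\begin{proof}
Let $M$ have at most $k$ factors. By \eqref{eq:relG}, $[\Delta,M]$ is a sum of terms $\cB M'$, where $M'$ has at most $k+1$ factors. Hence
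\[
\ip{\Delta Mw,Mw}\leq\big(n_k(\Delta w)+Cn_{k+1}(w)\big)\,n_k(w).
\]
This gives $n_{k+1}(w)\leq C(n_k(\Delta w)+n_k(w))$, and we conclude by induction.
\end{proof}

Let $\mathcal H$ be the ultrapower of $L^2(\R^n)$. It is the Hilbert space of bounded sequences modulo those with $\lim\norm{w_j}=0$. Bounded sequences of operators act on it. Let $\cD'\subseteq\mathcal H$ consist of the classes of sequences for which $\norm{\Delta^kw_j}$ is bounded for each $k$. We always represent its elements by such sequences.

By Lemma \ref{lem:nelson} and the inequality $\norm{G_aw}^2\leq\norm w\norm{G_a^2w}$, the $G_a$ act on $\cD'$ as symmetric operators. They commute there with $\chi^w$. The operator $\Delta$ is a bijection of $\cD'$. Put
\[
\cD=\{w\in\cD':\chi^ww=w\},\qquad\cK=\overline{\cD}.
\]

\begin{prop}\label{prop:limit}
\begin{enumerate}
\item There is a unitary representation $\sigma$ of $H$ on $\cK$ with $d\sigma(Z_a)=iG_a$ on $\cD$. The space $\cD$ is dense in the space of $C^1$ vectors.
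\item If $w=(w_j)\in\cD$, then $(iG_a(t)w_j)$ represents $d\sigma(Z_a(t))w$.
\item If $\ip{\Delta w_j,w_j}$ is bounded and $\lim\norm{(1-\chi^w)w_j}=0$, then $(w_j)\in\cK$.
\item The sequence $\phi^w$ defines a bounded self-adjoint operator $\Phi$ on $\cK$ which commutes with $\sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) The space $\cD$ is stable under the $G_a$ and under $\Delta^{-1}$. By \eqref{eq:relG}, $Z\mapsto iG_Z$ preserves brackets on $\cD$ and vanishes in degrees greater than $N$. So it is a representation of $\fh$. Since $\Delta\geq1$ and $\Delta\cD=\cD$, the operator $\Delta$ is essentially self-adjoint on $\cD$. By Nelson's theorem \cite[Theorem 5]{Nel}, this implies that the representation integrates to $H$. Density follows because $\cD$ is a core for $\Delta$.

(b) Expand $G_a(t)w_j$ by Taylor's formula to order $N$. By \eqref{eq:relG} and \eqref{eq:gronwall} the remainder is $O(\mu^{-1})$.

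(c) Take $f\in C_c(\R)$ equal to $1$ near $0$. The sequence $(f(\Delta/\lambda)w_j)$ lies in $\cD'$, and it tends to $(w_j)$ as $\lambda\to\infty$. It lies in $\cD$, because $\norm{[\chi^w,\Delta^{-1}]}\to0$ and $f(\Delta/\lambda)$ is a continuous function of $\Delta^{-1}$.

(d) By \eqref{eq:product}, $\norm{(1-\chi^w)\phi^w}\to0$. By \eqref{eq:ims}, $\norm{[G_a,\phi^w]}\to0$. So (c) gives $\Phi\cD\subseteq\cK$, and $\ip{\Phi w,G_aw'}=\ip{\Phi G_aw,w'}$ for $w,w'\in\cD$. As $\cD$ is a core for each generator, $\Phi$ commutes with $\sigma$.
\end{proof}

\subsection{Monotonicity}\label{sec:mono}
\begin{prop}\label{prop:mono}
The restriction of $\sigma$ to $\cK_1=\overline{\Phi\cK}$ is monotone.
\end{prop}
\begin{proof}
We may assume $\cK_1\neq0$. Let $\sQ(t)=-i\,d\sigma(X_2(t))$, which on $\cD$ is represented by $G_1(t)$. For fixed $t$, \eqref{eq:product}, \eqref{eq:hess} and \eqref{eq:ode} give
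\begin{equation}\label{eq:freeze}
\norm{\phi^w\big(G_1(t)-g(t,z_*)\big)}\leq C\ell r+o(1).
\end{equation}
Applying this to some $w\in\cD$ with $\Phi w\neq0$, we get
\begin{equation}\label{eq:value}
|g(t,z_*)|\leq C(1+\ell r).
\end{equation}
Along the ultrafilter one of the following two cases holds.

\emph{Case 1: $\gamma\leq\mu^{-1/3}$.} Then $\ell r\leq4\mu^{-1/6}$. By \eqref{eq:freeze}, $\sQ(t)$ acts on $\cK_1$ as the scalar $\alpha(t)=\lim g(t,z_*)$. Thus $\alpha$ is a polynomial of degree less than $N$. By \eqref{eq:psi} it never passes from positive to negative values. If $\alpha=0$, take $e=1$. If $\alpha\neq0$ has constant sign, take $e=|\alpha|$. Otherwise $\alpha$ changes sign at exactly one point $t_1$, and we take $e=\alpha/(t-t_1)$. In each case $\alpha/e$ is nondecreasing.

\emph{Case 2: $\gamma>\mu^{-1/3}$.} By \eqref{eq:ode}, $\gamma^{-1}\nabla g(t,z_*)$ converges to a nonzero polynomial $b(t)$ with values in $\R^{2n}$, of degree less than $N$. Put $R=\mu^{3/4}\gamma$. Then
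\[
r/R\to0,\qquad\gamma R\to\infty,\qquad R/(\mu\gamma)\to0,\qquad R\leq C\hbar^{-1/2}.
\]
Together with \eqref{eq:hess} and \eqref{eq:value}, this shows that for each $t$,
\begin{equation}\label{eq:linear}
(\gamma R)^{-1}g(t,z_*+Ry)\longrightarrow b(t)\cdot y\qquad\text{in }C^\infty(\{|y|\leq1\}).
\end{equation}

Fix $s<t$ with $b(s)\neq0$, a vector $\zeta$ with $b(s)\cdot\zeta=1$, and a constant $c>0$. Put $\lambda=b(t)\cdot\zeta$. By \eqref{eq:linear} and the implicit function theorem there is $\delta>0$ such that each line of direction $\zeta$ through $B(z_*,\delta R)$ meets $\{g(s,\cdot)=c\}$ at exactly one point of $B(z_*,R)$. For $z\in B(z_*,\delta R)$, let $\rho(z)$ be the value of $g(t,\cdot)$ at that point of the line through $z$. By \eqref{eq:psi},
\[
\rho\geq0.
\]
Taylor's formula along the lines gives
\begin{equation}\label{eq:division}
g(t,\cdot)=E\,\big(g(s,\cdot)-c\big)+\rho,
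\end{equation}
where $E$ is the quotient of the averages of $\zeta\cdot\nabla g(t,\cdot)$ and $\zeta\cdot\nabla g(s,\cdot)$ over a segment. By \eqref{eq:linear}, in the variable $y$ the function $E$ tends to $\lambda$ in $C^\infty$, and $\rho/(\gamma R)$ is bounded in $C^\infty$.

We multiply \eqref{eq:division} by $\phi^2$ and quantize. On $\supp\phi$ we have $|\rho|\leq C(1+\gamma r)$ by \eqref{eq:value} and \eqref{eq:division}, and $|\partial^\alpha\rho|\leq C_\alpha\gamma R^{1-|\alpha|}$ for $\alpha\neq0$. So the derivatives of order at least $2$ of $\phi^2\rho$ are $O(r^{-2}+\gamma/r)=o(1)$. By \eqref{eq:garding},
\[
(\phi^2\rho)^w\geq-o(1).
\]
Let $f$ be $\phi^2$ or $\phi^2E$. Its derivatives of order $k$ are $O(r^{-k})$, so \eqref{eq:product} gives $(fg(t'))^w=f^wG_1(t')+o(1)$ for $t'=s,t$. Moreover $(\phi^2)^w=(\phi^w)^2+o(1)$ and $(\phi^2E)^w=\lambda(\phi^w)^2+o(1)$. Testing on $w\in\cD$ and passing to the limit, we obtain
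\begin{equation}\label{eq:positive}
\big\langle\big(\sQ(t)-\lambda\sQ(s)+c\lambda\big)\Phi w,\Phi w\big\rangle\geq0.
\end{equation}

Letting $c\to\infty$ in \eqref{eq:positive} shows that $\lambda\geq0$. Thus $b(t)\cdot\zeta\geq0$ whenever $b(s)\cdot\zeta=1$, which means that $b(t)$ is a nonnegative multiple of $b(s)$. Since this holds for all $s<t$ with $b(s)\neq0$, we have $b(t)=e(t)b_0$ for a fixed vector $b_0$ and a nonzero polynomial $e\geq0$. In particular $\lambda=e(t)/e(s)$.

Letting $c\to0$ in \eqref{eq:positive} gives $e(s)\sQ(t)-e(t)\sQ(s)\geq0$ on $\Phi\cD$, which is dense in the $C^1$ vectors of $\cK_1$. The restriction $e(s)\neq0$ is removed by continuity.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}\label{sec:end}
We prove \eqref{eq:goal}. By \eqref{eq:normal}, $\norm{G_av_j}\leq K$ when $d_a\geq2$, where now $G_a=G_a(t)$ and norms include integration in $t$. By \eqref{eq:identity},
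\[
\norm{\partial_tv_j}^2+\norm{G_1v_j}^2\leq1+K.
\]
So the functions $v_j$ are uniformly bounded and equicontinuous. They define a continuous map $v:\R\to\mathcal H$ supported in $[-1,1]$. Equicontinuity lets us exchange limits and integrals in $t$ below.

By \eqref{eq:normal}, $v(t)$ is fixed by $\phi^w$, hence by $\chi^w$. By \eqref{eq:gronwall}, the averages $\int\theta(t)v_j(t)\,dt$ with $\theta\in C_c(\R)$ satisfy the hypotheses of Proposition \ref{prop:limit}(c). Hence $v(t)\in\cK$, and so $v(t)=\Phi v(t)\in\cK_1$.

Let $\pi=\Ind\sigma$. The algebraic tensor product $C^\infty_c(\R)\otimes\cD$ is dense in the $C^1$ vectors of $\pi$, as one sees by cutting off and mollifying in $t$ and using Proposition \ref{prop:limit}(a). Let $w$ belong to this tensor product, and let $w_j(t)$ represent it. By Proposition \ref{prop:limit}(b),
\[
|\ip{v,d\pi(Z_a)w}|=\lim|\ip{G_av_j,w_j}|\leq C_K\norm w.
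\]
The same argument applies to $d\pi(X_1)=\partial_t$. It also gives $|\ip{v,d\pi(D)^*w}|\leq\norm w$, by \eqref{eq:normal}. Thus $v$ is a $C^1$ vector of $\pi$ and
\begin{equation}\label{eq:Dv}
\norm{d\pi(D)v}\leq1.
\end{equation}

Next, $\ip{A_\mu w_j,w_j}\leq K^{-2}\sum_a\norm{G_aw_j}^2+\mu^{-2}\norm{w_j}^2$. Testing \eqref{eq:kappa} with $w_j$ gives
\[
\lim\kappa_{\mu_j}(v_j)\leq\norm{v-w}+K^{-1}\sum_a\norm{d\pi(Z_a)w}.
\]
By density this holds for every $C^1$ vector $w$. The vector $v$ lies in the subrepresentation induced from $\cK_1$. So Proposition \ref{prop:mono}, Corollary \ref{cor:approx} and \eqref{eq:Dv} provide $w$ for which the right-hand side is at most $C_1K^{-1/N}$. This proves \eqref{eq:goal}, and with it Theorems \ref{thm:scale} and \ref{thm:model}.\qed

\section{Proof of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}\label{sec:proofs}
What remains is standard microlocal analysis.
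\begin{itemize}
\item Section \ref{sec:max} proves Theorem \ref{thmC} and the implication (a)$\implies$(b) of Theorem \ref{thmB}.
\item Section \ref{sec:solv} proves the other implications.
\end{itemize}
We may assume that the kernel of $P$ has compact support. Fix $s$, let $\Lambda=(1+|D|^2)^{1/2}$, and put
\[
w=\Lambda^{s+m-1}u,\qquad A=\Lambda^sP\Lambda^{1-s-m}.
\]
The operator $A$ has order one and principal symbol $a=|\xi|^{1-m}p$. Moreover $\norm{Aw}=\norm{Pu}_s$ and $\norm{A^*w}=\norm{P^*u}_s+O(\norm w)$.

\subsection{The maximal estimate}\label{sec:max}
Let $\theta\in C^\infty_c(\Omega)$ be supported where $(\Psi)$ holds, with $\theta=1$ near $\overline V$. By pseudolocality it is enough to prove
\[
\norm{\theta Aw}\leq C\big(\norm{A^*w}+\norm w_\epsilon\big),
\]
where $\epsilon=0$ in the analytic case and $\epsilon=1/N$ in the smooth case. The commutators of a first order operator with a dyadic partition of unity in $D$ form a bounded operator $L^2\to\ell^2(L^2)$. So we may work on one dyadic shell $|\xi|\sim\hbar^{-1}$. After a finite partition of unity, it suffices to show that
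\begin{equation}\label{eq:micro}
\norm{\Op(\beta a)f}\leq C\big(\norm{\Op(\beta\bar a)f}+\hbar\mu_*\norm f\big),\qquad f\in L^2(\R^d),
\end{equation}
for $\beta\in C^\infty_c$ supported close enough to a given point $(x,\xi)$ with $x\in\supp\theta$ and $\xi\neq0$.

Estimate \eqref{eq:micro} tolerates errors $O(\hbar)$. It is therefore invariant under multiplication of $a$ by a nonvanishing function. By Egorov's theorem on Fourier integral operators \cite[Chapter 11]{Zwo}, it is also invariant under local canonical transformations. In particular it is trivial where $a\neq0$.

At a zero of $a$ we may assume $\partial_{\xi_1}a\neq0$, and then $\xi'=(\xi_2,\dots,\xi_d)\neq0$ by Euler's identity. The preparation theorem of Weierstrass, or that of Malgrange in the smooth case, gives
\[
\bar a=c\cdot\big(\xi_1+\lambda(x,\xi')\big),
\]
where $c\neq0$ and $\lambda$ are homogeneous and complex valued. Put $t=x_1$ and $n=d-1$. Let $\Xi_t$ be the flow on $\R^{2n}$ of the time dependent Hamiltonian $\Re\lambda(t,\cdot)$. The canonical transformation
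\[
(t,\tau,z)\mapsto\big(t,\ \tau-\Re\lambda(t,\Xi_tz),\ \Xi_tz\big)
\]
pulls $\xi_1+\lambda$ back to $\tau+iq$, where $q(t,z)=\Im\lambda(t,\Xi_tz)$. The function $q$ is real analytic if $p$ is, and condition $(\Psi)$ for $p$ gives \eqref{eq:psi}.

We may thus assume that $\bar a=\tau+iq$ and that $\beta$ is supported near the origin. Choose $\vartheta\in C^\infty_c(-T,T)$ equal to $1$ near the $t$-projection of $\supp\beta$, and put $f_1=\vartheta\Op(\beta)f$. Then
\[
\Op(\beta\bar a)f=-i\hbar Lf_1+O(\hbar\norm f),\qquad\Op(\beta a)f=-i\hbar(\partial_t+Q)f_1+O(\hbar\norm f),
\]
and $\norm{(1-\Pi)f_1}=O(\hbar\norm f)$. So \eqref{eq:micro} follows from Theorem \ref{thm:model}.

\subsection{Local solvability}\label{sec:solv}
\emph{(b)$\implies$(c).} We use H\"ormander's commutator argument \cite{Hor55}. Take $x_0=0$, and modify the coordinates $x_j$ away from $0$ so that they have compact support. Write $A=A_1+iA_2$ with $A_k$ symmetric. By (b),
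\[
\norm{A_kw}\leq C\big(\norm{P^*u}_s+\norm w\big).
\]
The operators $B_{kj}=i[A_k,x_j]$ have order zero, and their symbols are the real and imaginary parts of $\partial_{\xi_j}a$. These have no common zero near $x=0$, by Euler's identity and the principal type condition. So for $u$ supported near $0$,
\[
\norm w^2\leq C\sum_{k,j}\norm{B_{kj}w}^2+C\norm w_{-1}^2.
\]
Expanding one commutator in $\ip{B_{kj}w,B_{kj}w}$ gives
\[
\norm{B_{kj}w}^2\leq\norm{x_jw}\,\norm{A_kB_{kj}w}+\norm{A_kw}\,\norm{x_jB_{kj}w}\leq C\big(\norm{x_jw}+\norm w_{-1}\big)\big(\norm{A_kw}+\norm w\big).
\]
If $\supp u\subseteq B(0,\delta)$, then $\norm{x_jw}\leq2\delta\norm w+C_\delta\norm w_{-1}$ by pseudolocality. For $\delta$ small we conclude that
\begin{equation}\label{eq:apriori}
\norm u_{s+m-1}\leq C\big(\norm{P^*u}_s+\norm u_{s+m-2}\big),\qquad u\in C^\infty_c(B(0,\delta)).
\end{equation}

On a smaller ball the last term can be dropped. Otherwise there are $u_j$ with supports shrinking to $0$, with $\norm{u_j}_{s+m-1}=1$ and $\norm{P^*u_j}_s\to0$. By \eqref{eq:apriori} and Rellich's theorem, a subsequence converges to some $u=b(D)\delta_0\neq0$, with $b$ a polynomial and $P^*u=0$. Then the product of $\bar p(0,\xi)$ with the leading part of $b$ vanishes identically. This forces $p(0,\cdot)=0$, which contradicts the principal type condition.

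Replacing $s$ by $1-m-s$, we have $\norm u_{-s}\leq C\norm{P^*u}_{1-m-s}$ for $u$ supported near $0$. The Hahn--Banach theorem gives (c).

\emph{(c)$\implies$(d)} is clear, and \emph{(d)$\implies$(a)} is the theorem of Moyer and H\"ormander \cite[Corollary 26.4.8]{Hor}. This proves Theorem \ref{thmB}. Theorem \ref{thmA} is the implication (a)$\implies$(c).\qed

\begin{thebibliography}{CGGP92}
\bibitem[AMY22]{AMY} I.~Androulidakis, O.~Mohsen and R.~Yuncken. A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer-Nourrigat conjecture. arXiv:2201.12060.
\bibitem[BF73]{BF} R.~Beals and C.~Fefferman. On local solvability of linear partial differential equations. \emph{Ann. of Math.} 97 (1973).
\bibitem[Bro73]{Bro} I.~D.~Brown. Dual topology of a nilpotent Lie group. \emph{Ann. Sci. \'Ecole Norm. Sup.} 6 (1973).
\bibitem[CGGP92]{CGGP} M.~Christ, D.~Geller, P.~G{\l}owacki and L.~Polin. Pseudodifferential operators on groups with dilations. \emph{Duke Math. J.} 68 (1992).
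\bibitem[CG90]{CG} L.~Corwin and F.~P.~Greenleaf. \emph{Representations of nilpotent Lie groups and their applications, Part I}. Cambridge University Press, 1990.
\bibitem[Den06]{Den} N.~Dencker. The resolution of the Nirenberg--Treves conjecture. \emph{Ann. of Math.} 163 (2006).
\bibitem[Ego75]{Ego} Yu.~V.~Egorov. Subelliptic operators. \emph{Russian Math. Surveys} 30 (1975).
\bibitem[Heb98]{Heb} W.~Hebisch. On operators satisfying the Rockland condition. \emph{Studia Math.} 131 (1998).
\bibitem[HN85]{HN} B.~Helffer and J.~Nourrigat. \emph{Hypoellipticit\'e maximale pour des op\'erateurs polyn\^omes de champs de vecteurs}. Birkh\"auser, 1985.
\bibitem[H\"or55]{Hor55} L.~H\"ormander. On the theory of general partial differential operators. \emph{Acta Math.} 94 (1955).
\bibitem[H\"or85]{Hor} L.~H\"ormander. \emph{The analysis of linear partial differential operators I--IV}. Springer, 1983--1985.
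\bibitem[Kir62]{Kir} A.~A.~Kirillov. Unitary representations of nilpotent Lie groups. \emph{Russian Math. Surveys} 17 (1962).
\bibitem[Ler88]{Ler88} N.~Lerner. Sufficiency of condition $(\psi)$ for local solvability in two dimensions. \emph{Ann. of Math.} 128 (1988).
\bibitem[Ler94]{Ler94} N.~Lerner. Nonsolvability in $L^2$ for a first order operator satisfying condition $(\psi)$. \emph{Ann. of Math.} 139 (1994).
\bibitem[Ler06]{Ler06} N.~Lerner. Cutting the loss of derivatives for solvability under condition $(\Psi)$. \emph{Bull. Soc. Math. France} 134 (2006).
\bibitem[Ler10]{Ler10} N.~Lerner. \emph{Metrics on the phase space and non-selfadjoint pseudo-differential operators}. Birkh\"auser, 2010.
\bibitem[Moh26]{Moh} O.~Mohsen. Microlocal maximal hypoellipticity from the geometric viewpoint: I. arXiv:2601.22122.
\bibitem[Nel59]{Nel} E.~Nelson. Analytic vectors. \emph{Ann. of Math.} 70 (1959).
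\bibitem[NT70]{NT} L.~Nirenberg and F.~Treves. On local solvability of linear partial differential equations, I and II. \emph{Comm. Pure Appl. Math.} 23 (1970).
\bibitem[Nou87]{Nou87} J.~Nourrigat. In\'egalit\'es $L^2$ et repr\'esentations de groupes nilpotents. \emph{J. Funct. Anal.} 74 (1987).
\bibitem[Nou91]{Nou91} J.~Nourrigat. Syst\`emes sous-elliptiques II. \emph{Invent. Math.} 104 (1991).
\bibitem[Tr\'e84]{Tre} J.-M.~Tr\'epreau. \emph{Sur la r\'esolubilit\'e analytique microlocale des op\'erateurs pseudodiff\'erentiels de type principal}. Thesis, Universit\'e de Reims, 1984.
\bibitem[Zwo12]{Zwo} M.~Zworski. \emph{Semiclassical analysis}. American Mathematical Society, 2012.
\end{thebibliography}
\end{document}
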